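\documentclass[12pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}

\title[Spectral gap of frame flows in variable curvature]{The essential spectral gap of the frame flow for almost every negatively curved metric}
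\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost every negatively curved metric on a closed manifold of dimension at least three, we find the largest half-plane to which the resolvent of the frame flow continues meromorphically. It is $\{\Re z>\frac12\Pr(-2\psi)\}$, where $\psi$ is the logarithmic unstable Jacobian. Every smaller half-plane contains finitely many poles, and the resolvent grows polynomially there. There is no continuation through the real point of the boundary. Correlations therefore have an asymptotic expansion with an explicit and optimal remainder. We assume neither pinching nor regularity of the stable and unstable bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected oriented manifold of dimension $n\geq3$ and let $g$ be a smooth metric of negative sectional curvature. Its geodesic flow $(\varphi_t)$ on $SM$ is Anosov. Parallel transport along geodesics lifts it to the \emph{frame flow} $(\Phi_t)$ on the bundle $FM$ of oriented orthonormal frames. This is a principal bundle over $SM$ with group $G=SO(n-1)$, and the flow commutes with $G$. It preserves the natural volume $\mu$ and a splitting
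\begin{equation}\label{eq:splitting}
T(FM)=E^u\oplus E^s\oplus\R X\oplus\mathbb V,
\end{equation}
where $X$ is the generator and $\mathbb V$ is tangent to the fibers.

The decay of correlations is encoded in the resolvent
\[
\RR(z)=(X+z)^{-1}=\int_0^\infty e^{-zt}e^{-tX}\,dt,\qquad \Re z>0.
\]
On each fiberwise Fourier mode it continues meromorphically to $\mathbb C$. There are infinitely many modes, however, and their poles may accumulate. We determine how far the whole resolvent continues when the curvature is variable.

\medskip
\textbf{Statement of the main result.} Let $\psi:SM\to(0,\infty)$ be the mean curvature (trace of the second fundamental form) of the unstable horospheres, which is the rate of expansion of unstable volume. With $\Pr$ the topological pressure of $(\varphi_t)$, set
\[
\gamma(g):=-\tfrac12\Pr(-2\psi).
\]
Ruelle's inequality gives $\gamma(g)\geq\frac12\min\psi$. So $\gamma(g)\geq\frac{n-1}2$ if the curvature is at most $-1$, with equality for hyperbolic metrics. As usual, the polar parts of a \emph{meromorphic} family of operators are required to have finite rank.

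\begin{theorem}[Meromorphic continuation and its optimality]\label{thm:main}
There is a compactly supported probability measure $\nu$ on $C^\infty(M,S^2T^*M)$ with the following property. For every smooth metric $g_0$, and for $\nu$-almost every $h$ such that $g=g_0+h$ is a negatively curved metric:

\emph{(i)} $\RR(z):C^\infty(FM)\to\mathcal D'(FM)$ continues meromorphically to $\{\Re z>-\gamma(g)\}$. For every $\varepsilon>0$ it has finitely many poles in $\{\Re z\geq-\gamma(g)+\varepsilon\}$, and there are $C,N$ such that
\[
\|\RR(z)\|_{H^N\to H^{-N}}\leq C|z|^N,\qquad -\gamma(g)+\varepsilon\leq\Re z\leq1,\quad|\Im z|\geq C.
\]

\emph{(ii)} $\RR(z)$ has no meromorphic continuation to any neighborhood of $z=-\gamma(g)$.
\end{theorem}

This is the notion of ``almost every'' of Hunt, Sauer and Yorke \cite{HSY}. The measure $\nu$ is explicit, see \S\ref{sec:random}. It can be replaced by any of its dilates, so the metrics in question are $C^\infty$-dense among negatively curved metrics.

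\begin{corollary}\label{cor:mixing}
Let $g$ be as in Theorem~\ref{thm:main}. For every $\varepsilon>0$ there is $N$ such that, for $f_1,f_2\in C^\infty(FM)$ and $t\geq0$,
\begin{equation}\label{eq:expansion}
\int(f_1\circ\Phi_{-t})f_2\,d\mu=\sum_{\Re z_i>-\gamma(g)+\varepsilon}\operatorname*{Res}_{z=z_i}e^{zt}\langle\RR(z)f_1,f_2\rangle
+O\bigl(e^{-(\gamma(g)-2\varepsilon)t}\|f_1\|_{H^N}\|f_2\|_{H^N}\bigr).
\end{equation}
The sum is finite. Its only term with $\Re z_i\geq0$ is $\mu(FM)^{-1}\int f_1\,d\mu\int f_2\,d\mu$. No expansion in finitely many terms $t^ke^{z_it}$ with finite rank coefficients has a remainder that decays exponentially faster than $e^{-\gamma(g)t}$.
\end{corollary}

\textbf{Existing results.} On hyperbolic manifolds, exponential mixing of the frame flow goes back to Moore \cite{Moore}. Guillarmou and K\"uster \cite{GK} continued its resolvent to $\{\Re z>-1\}$ in dimension three. Namazi \cite{Na} treats hyperbolic manifolds of any dimension with the Borel--Weil calculus of Ceki\'c and Lefeuvre \cite{CL}, and states a continuation away from the lines $\Re z\in-\frac{n-1}2-\Z_{\geq0}$. He asks whether the resolvent is meromorphic on these lines, and what happens in variable curvature. These questions are our starting point, although we use no result of \cite{GK,Na}. Both papers depend on the smoothness of $E^u$ and $E^s$.

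In variable curvature, the frame flow is ergodic in odd dimensions other than seven \cite{BG}, for generic metrics \cite{Brin}, and under strict quarter pinching \cite{ZZ}. Rapid mixing is proved in \cite{CL}. Wu \cite{Wu} recently showed that every ergodic frame flow mixes exponentially. His theorem applies to more metrics and more measures than ours, but its rate is not explicit. To our knowledge, the width of the half-plane of continuation was not known for the frame flow of any metric that is not locally symmetric.

The number $\frac12\Pr(-2\psi)$ is what one finds by pretending that distinct orbits contribute with independent phases. Dolgopyat and Pollicott \cite{DP} and Faure and Weich \cite[Conjecture C.6]{FW} conjectured that it is the essential spectral gap of generic hyperbolic systems. Tsujii \cite{Ts} obtained an explicit gap for prevalent expanding semiflows, and Gossart \cite{Go} studied flat traces of random partially expanding maps. Moy \cite{Moy1} found the conjectured value at low frequencies for random covers of Anosov surfaces. For a fixed Fourier mode, an explicit gap and a band structure are given by Faure and Tsujii \cite{FT}. Theorem~\ref{thm:main} proves the conjectured value for the frame flow, where all representations of $G$ must be controlled at once.

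\medskip
\textbf{The strategy.} Let $\Lambda$ be the joint frequency in the directions $\R X\oplus\mathbb V$.
\begin{itemize}
\item A correlation is a sum over geodesics joining two points, with phases given by their lengths and holonomies. As proposed in \cite[Appendix C]{FW}, we look for square-root cancellation up to time $A\log\Lambda$, with $A$ arbitrarily large. The second moment is a sum over pairs of geodesics.
\item Suppose that a pair visits some small ball exactly once. Changing the metric in this ball moves the length and the holonomy of one geodesic in \emph{every} direction of $\R\times G$, and leaves the other geodesic unchanged. Such pairs average to zero, whatever the representation (Section~\ref{sec:variation}). Perturbations localized in small balls are also used in the study of spectral statistics, see \cite{Moy2}.
\item The other pairs run along each of their pieces at least twice, like the orbit pairs of Sieber and Richter \cite{SR}. Their total weight is essentially that of the diagonal (Section~\ref{sec:counting}).
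\item An anisotropic norm in the spirit of \cite{BT} extends the estimate from logarithmic times to all times (Section~\ref{sec:resolvent}).
\item For (ii) we bound a mean square over the representations from below, using the positivity of the heat kernel of $G$ and a fourth moment (Section~\ref{sec:optimal}). The use of a positive kernel to isolate the diagonal is borrowed from \cite{JN,Naud}.
\end{itemize}

\textbf{Perspectives.} The method says nothing about an individual metric. In particular it does not touch Brin's conjecture \cite{Brin} that holonomy $SO(n)$ implies ergodicity. We expect the whole line $\Re z=-\gamma(g)$ to be a natural boundary almost surely, but we prove this only at its real point.

\section{Frame bundles and random metrics}

\subsection{Fourier decomposition}
Fix a reference metric on $M$. The positive symmetric square root identifies the frame bundle of any metric $g$ with the reference one. This identification commutes with $SO(n)$, and over $x$ it depends only on $g(x)$. So all frame flows act on the same manifold $FM$. We give $FM$ the metric induced by the reference metric, and use its Laplacian $\Delta\geq0$ to define Sobolev norms.

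Let $d=\dim G\geq1$ and let $\Delta_G\geq0$ be the Casimir operator. It commutes with $X$ and $\Delta$. A function has \emph{type} $\lambda\geq0$ if $\Delta_Gf=\lambda^2f$, and $\RR_\lambda$ is the restriction of $\RR$ to this type. Functions of type $\lambda$ are the sections of a vector bundle over $SM$. By \cite{FS} and \cite[\S3]{DZ}, each $\RR_\lambda(z)$ continues meromorphically to $\mathbb C$, and on any compact set it is meromorphic as a map $H^s\to H^{-s}$ for $s$ large.

\subsection{Sums over geodesics}
Each homotopy class of paths from $x$ to $y$ contains one geodesic $\sigma$. Let $\ell_\sigma$ be its length, $v_-$ and $v_+$ its initial and final velocities, and $J_\sigma$ the Jacobian at $y$ of polar coordinates centered at $x$. Fix finitely many smooth local sections $\fs_i$ of $FM\to SM$, with bounded derivatives. Fix also smooth functions $\kappa_i\geq0$, compactly supported in their domains, with $\sum\kappa_i^2=1$. When $v_-$ and $v_+$ lie in the domains of $\fs_i$ and $\fs_{i'}$, define the \emph{holonomy} $k_\sigma\in G$ by
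\[
\Phi_{\ell_\sigma}\fs_i(v_-)=\fs_{i'}(v_+)k_\sigma .
\]
For $\rho\in C_c^\infty(0,\infty)$, polar coordinates give
\begin{multline}\label{eq:polar}
\int\rho(t)\int_{FM}f_1\,(f_2\circ\Phi_t)\,d\mu\,dt\\
=\iint_{M\times M}\sum_{\sigma:x\to y}\frac{\rho(\ell_\sigma)}{J_\sigma}\int_Gf_1(\fs_i(v_-)k)\,f_2(\fs_{i'}(v_+)k_\sigma k)\,dk\,dx\,dy .
\end{multline}
The inner integral does not depend on $i,i'$.

Write $\psi_t(v)=\int_0^t\psi(\varphi_sv)\,ds$ and $Z_t=\int_{SM}e^{-\psi_t}$. We use the following standard facts, see \cite{BR} for the last two. Their constants are locally uniform in the metric.
\begin{itemize}
\item $J_\sigma\asymp\exp\psi_{\ell_\sigma}(v_-)$ for $\ell_\sigma\geq1$, and $J_\sigma$ is unchanged by reversing $\sigma$.
\item For $\varepsilon_0$ small, the integrals of $\psi$ along two $\varepsilon_0$-close orbit segments differ by $O(1)$.
\item If $\cS_t\subset SM$ is a maximal $(t,\varepsilon_0)$-separated set, the volume lemma gives $Z_t\asymp\sum_{v\in\cS_t}e^{-2\psi_t(v)}$. Hence $Z_{t+s}\leq CZ_tZ_s$ and
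\begin{equation}\label{eq:Z}
t^{-1}\log Z_t\longrightarrow-2\gamma(g).
\end{equation}
\end{itemize}
By structural stability, $\gamma(g)$ is continuous in $g$.

\subsection{The measure $\nu$}\label{sec:random}
Fix a finite atlas and $\chi\in C_c^\infty(B(0,2))$, $\chi\geq0$, equal to $1$ on $B(0,1)\subset\R^n$. For each large integer $j$, choose points $x_\alpha$ in the charts such that the coordinate balls $B(x_\alpha,2^{-j-1})$ cover $M$. Choose them so that the \emph{cells} $B(x_\alpha,2^{1-j})$ stay in fixed compact parts of the charts and have bounded overlap. We call $j$ the \emph{level} of these cells. In the coordinate $z=2^j(x-x_\alpha)$ put $h_{\alpha,l}=\chi(z)p_l(z)$, where $(p_l)$ is a fixed basis of the symmetric tensors $\sum p_{uv}(z)\,dx^udx^v$ with affine coefficients. Set
\[
h(\xi)=\sum_j2^{-j^2}\sum_{\alpha\text{ of level }j}\ \sum_l\xi_{\alpha,l}\,h_{\alpha,l},\qquad \xi_{\alpha,l}\in[-1,1].
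\]
The term of level $j$ has $C^m$ norm $O_m(2^{-j^2+mj})$. Let the $\xi_{\alpha,l}$ be independent, with a common density in $C_c^\infty(-1,1)$. We let $\nu$ be the law of $h(\xi)$, and write $g=g_0+h(\xi)$ and $\xi_\alpha=(\xi_{\alpha,l})_l$.

An \emph{$\varepsilon$-box} is a set $\cO$ of parameters, defined by open conditions on finitely many coordinates, together with numbers $a>0$ and $\gamma_1>4\varepsilon$ such that the following holds. The tensors $g$, $\xi\in\cO$, are uniformly positive definite, have curvature at most $-a^2$, and satisfy $|\gamma(g)-\gamma_1|\leq\varepsilon$ and
\begin{equation}\label{eq:pressure}
\sum_{v\in\cS_t}e^{2\gamma't-2\psi_t(v)}\leq C\quad(t\geq0),\qquad\gamma':=\gamma_1-\varepsilon .
\end{equation}
Every parameter with $g$ negatively curved and $\gamma(g)>4\varepsilon$ lies in an $\varepsilon$-box. Indeed, \eqref{eq:pressure} follows near it from \eqref{eq:Z} at one large time and from submultiplicativity. Countably many boxes cover these parameters. It is therefore enough to prove almost sure statements on a fixed box. From now on, $\E$ is the expectation restricted to $\cO$, and constants may depend on $\cO$.

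\medskip
\textbf{Some notation.} The parameter $\Lambda$ is a large power of $2$, and $A\geq1$ is fixed. We put
\[
T=A\log\Lambda,\qquad j=\lfloor(\log\Lambda)^{1/3}\rfloor,\qquad r=C_02^{-j},
\]
where $C_0$ is such that cells of level $j$ have diameter less than $r/2$. Note that $2^{j^2}=\Lambda^{o(1)}$, while $T=2^{o(j)}$. Factors $\Lambda^{o(1)}$ may depend on $A$ and on orders of differentiation, but not on $x$, $y$, $\xi$ or the geodesics. Let $g^\flat$ be the metric obtained from $g$ by setting all coordinates of level $j$ to zero. For $\Lambda$ large, the box imposes no condition on these coordinates.

\subsection{The technical result leading to Theorem~\ref{thm:main}}

\begin{theorem}\label{thm:modes}
For almost every $\xi$ in an $\varepsilon$-box there are $s,N,C$ such that, for every type $\lambda$, $\RR_\lambda(z)$ is holomorphic and satisfies
\[
\|\RR_\lambda(z)\|_{H^s\to H^{-s}}\leq C(\lambda+|z|)^N
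\]
in the region $-\gamma'+2\varepsilon\leq\Re z\leq1$, $\lambda+|\Im z|\geq C$.
\end{theorem}

\begin{lemma}
Theorem~\ref{thm:modes} implies Theorem~\ref{thm:main}\,(i). Theorem~\ref{thm:main} implies Corollary~\ref{cor:mixing}.
\end{lemma}

\begin{proof}
The types are orthogonal in every $H^s$, and a factor $\lambda^N$ costs $N$ derivatives. So the bounds of Theorem~\ref{thm:modes} can be summed over $\lambda$. What remains is finitely many types in a compact set of $z$, where each $\RR_\lambda$ is meromorphic. Since $\gamma'\geq\gamma(g)-2\varepsilon$, letting $\varepsilon\to0$ along a sequence gives (i).

For \eqref{eq:expansion}, fix $c>\gamma(g)$ and insert
\[
\RR(z)=\sum_{i<m}(z+c)^{-i-1}(c-X)^i+(z+c)^{-m}\RR(z)(c-X)^m
\]
into the inverse Laplace transform, with $m$ large. Then move the contour to a line without poles between $\Re z=-\gamma(g)+\varepsilon$ and $\Re z=-\gamma(g)+2\varepsilon$.

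Since $X$ is skew-adjoint on $L^2(\mu)$, the poles on $i\R$ are its eigenvalues, and the residues are the orthogonal eigenprojections. Thus there are finitely many ergodic components. The connected group $G$ preserves each of them, so there is only one, because $(\varphi_t)$ is ergodic. The eigenvalues then form a finite subgroup of $i\R$, which is trivial. Finally, the Laplace transform of an expansion with a better remainder would contradict (ii).
\end{proof}

\section{Variation of length and holonomy}\label{sec:variation}

\subsection{Dependence of a geodesic on the metric}
Let $\sigma$ be a geodesic segment of length $\ell\geq1$ in the universal cover, with velocity $v$. Deform the metric with derivative $h$, keeping the endpoints. The normal displacement $w$ of the geodesic solves
\[
w''+R(w,v)v=-F,\qquad w(0)=w(\ell)=0,\qquad
\langle F,e\rangle=(\nabla_vh)(v,e)-\tfrac12(\nabla_eh)(v,v)
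\]
for $e\perp v$. Hence $|w|''\geq a^2|w|-|F|$ in the sense of distributions, and
\begin{equation}\label{eq:green}
\sup|w|\leq a^{-2}\sup|F|,\qquad a^2\int|w|+|w'(0)|+|w'(\ell)|\leq\int|F| .
\end{equation}
In a parallel frame, $(\log J)'=\tr U$, where $U'+U^2+R(\cdot,v)v=0$ and $U\geq a$. The linearization of this Riccati equation is therefore uniformly contracting for $s\geq1$.

Apply these facts along the segment from $g^\flat$ to $g$, using $\|g-g^\flat\|_{C^3}=O(2^{-j^2+3j})$. For a homotopy class of length in $[1,T]$, we find that the two geodesics and their velocities stay at distance $o(r)$, and that
\begin{equation}\label{eq:flat}
|\ell-\ell^\flat|+|\log J-\log J^\flat|=o(1).
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $(g_\theta)$ be a family of metrics on the universal cover with uniformly bounded derivatives. Suppose that it equals $g$ at $\theta=0$, and is independent of $\theta$ outside the unit balls around one or two points of $\sigma$. Consider the $g_\theta$-geodesic with the same endpoints as $\sigma$. At $\theta=0$, the derivatives of order $m\geq1$ of its length, its parallel transport and $\log J$ are $O_m(\ell^{C_m})$. Those of its end velocities are $O_m(e^{-aD/2})$, if the centers of the balls are at distance at least $D$ from the endpoints.
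\end{lemma}

\begin{proof}
In Fermi coordinates along $\sigma$, the geodesic is a graph $w_\theta(s)$ with zero boundary values. It solves $w''=\mathcal N(s,w,w',\theta)$, where $\mathcal N$ has uniformly bounded derivatives and depends on $\theta$ only for $s$ near the parameters $s_i$ of the centers. Put $\omega(s)=\sum_ie^{-a|s-s_i|/2}$. A derivative $u=\partial_\theta^\beta w_\theta|_{\theta=0}$ solves $u''+R(u,v)v=f$. Each term of $f$ is either bounded and supported near the $s_i$, or contains a product of lower derivatives of $w_\theta$ and $w_\theta'$. By induction $|f|\leq C\omega$. Since $|u|''\geq a^2|u|-|f|$ and $\omega''\leq a^2\omega/4$, the maximum principle gives $|u|\leq C\omega$. The equation then gives $|u'|\leq C\omega$.

This proves the claims on the velocities and the length. Parallel transport solves a linear equation whose coefficients vanish at $\theta=0$ and have $\theta$-derivatives $O(\omega)$. The claim on $\log J$ follows by differentiating the Riccati equation.
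\end{proof}

Moving the endpoints amounts to pulling the metric back by diffeomorphisms supported near them. So the lemma also bounds derivatives with respect to $(x,y)$ by powers of $\ell$.

\subsection{Separated tuples}
Fix $x,y\in M$ and a number $D\geq j$. Consider $q$ homotopy classes of paths from $x$ to $y$, whose $g^\flat$-geodesics $\sigma_1,\dots,\sigma_q$ have lengths $\ell_i\in[1,T]$. Repetitions are allowed. Let $I=\bigsqcup_i[0,\ell_i]$ and let $c:I\to M$ parametrize these geodesics.

\begin{definition}
The tuple is \emph{separated} if for some $i$ and some $s\in[D,\ell_i-D]$, the set $c^{-1}(B(c(s),r))\subset I$ is a single interval.
\end{definition}

This property does not depend on the coordinates of level $j$. For a separated tuple, relabel so that $i=1$. Choose a cell $\alpha$ of level $j$ with $c(s)\in B(x_\alpha,2^{-j-1})$, in a way that depends only on $g^\flat$ and the tuple. Freeze all coordinates other than $\xi_\alpha$ at arbitrary values, and consider the geodesics of $g$ in the given classes.

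These stay at distance $o(r)$ from those of $g^\flat$. So $\sigma_2,\dots,\sigma_q$ miss the cell, and none of their data depend on $\xi_\alpha$. The geodesic $\sigma_1$ crosses the cell once and enters the region $\chi=1$. In the universal cover it meets only one lift of the cell, so Lemma~\ref{lem:smooth} applies with $\theta=\xi_\alpha$. Write $\Psi(\xi_\alpha)=(\ell_{\sigma_1},k_{\sigma_1})\in\R\times G$, with $k_{\sigma_1}$ defined by any two sections whose domains contain the end velocities for all $\xi_\alpha$.

\begin{lemma}\label{lem:submersion}
At every $\xi_\alpha$, the differential of $\Psi$ has a right inverse of norm $O(2^{j^2+j})$.
\end{lemma}

\begin{proof}
Let $(v,e_1,\dots,e_{n-1})$ be the parallel frame along $\sigma_1$ that starts at $\fs_i(v_-)$, and let $h$ be supported in the cell. The variation of the length is $\frac12\int h(v,v)$. The variation of parallel transport is, up to sign, the integral of the variation of the Christoffel symbols in the direction $v$, plus the integral of $R(w,v)$. The normal block of the first integrand is
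\[
\tfrac12\bigl[(\nabla_vh)(e_u,e_{u'})+(\nabla_{e_u}h)(v,e_{u'})-(\nabla_{e_{u'}}h)(v,e_u)\bigr],
\]
and its first term integrates to zero. By \eqref{eq:green}, the curvature term and the variations of $\fs_i(v_-)$ and $\fs_{i'}(v_+)$ are $O(\int|F|)$. Therefore
\[
k^{-1}\dot k=\pm\Omega(h)+O\Bigl(\int|F|\Bigr),\qquad
\Omega(h)_{uu'}=\frac12\int\bigl[(\nabla_{e_u}h)(v,e_{u'})-(\nabla_{e_{u'}}h)(v,e_u)\bigr].
\]

Let $z_0$ be a point of $\sigma_1$ with $|z_0|\leq3/4$. Let $\theta^0,\dots,\theta^{n-1}$ be the constant covectors in the chart that are dual to the frame at $z_0$, and put $y^u=\theta^u(z-z_0)$. For a skew-symmetric matrix $\omega$ of norm one, set
\[
h_0=\chi\,\theta^0\otimes\theta^0,\qquad
h_\omega=\chi\sum_{u,u'\geq1}\omega_{uu'}\,y^u\,(\theta^{u'}\otimes\theta^0+\theta^0\otimes\theta^{u'}).
\]
These are combinations of the $h_{\alpha,l}$ with bounded coefficients. The geodesic spends a time $\asymp r$ in the cell. During this time the frame changes by $O(r)$ in the chart, and $y^u=O(r)$ for $u\geq1$.

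For $h_0$ we obtain $\dot\ell\asymp r$ and $\dot k=O(1)$. For $h_\omega$ we have, along $\sigma_1$,
\[
h_\omega=O(r),\qquad F=O(1),\qquad(\nabla_{e_u}h_\omega)(v,e_{u'})=2^j\chi\,\omega_{uu'}+O(1).
\]
So $\dot\ell=O(r^2)$ and $k^{-1}\dot k=\pm c\,\omega+O(r)$, where $c=2^j\int\chi\asymp1$. The resulting map $\R\oplus\mathfrak{so}(n-1)\to\R\oplus\mathfrak{so}(n-1)$ has an inverse of norm $O(r^{-1})$. The amplitude $2^{-j^2}$ accounts for the remaining factor.
\end{proof}

Let $\E_\alpha$ be the expectation in $\xi_\alpha$ alone.

\begin{lemma}\label{lem:oscillation}
\emph{(a)} Let $W(\xi_\alpha,t,k)=e^{-i\eta t}f(\xi_\alpha,k)$, where $\Delta_Gf=\lambda^2f$ and $\varsigma^2:=\eta^2+\lambda^2\geq1$. For every smooth function $\phi$ of $\xi_\alpha$ and every $m$,
\[
\bigl|\E_\alpha\bigl[\phi\,W(\xi_\alpha,\Psi(\xi_\alpha))\bigr]\bigr|\leq\Lambda^{o(1)}\varsigma^{d-m}\,\|\phi\|_{C^m}\max_{|\beta|\leq m}\sup|\partial_{\xi_\alpha}^\beta f| .
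\]
\emph{(b)} The law of $k_{\sigma_1}$ under $\E_\alpha$ has a density at most $\Lambda^{o(1)}$ with respect to Haar measure.
\end{lemma}

\begin{proof}
Let $(Y_u)$ be an orthonormal basis of left-invariant fields on $\R\times G$, so that $W=-\varsigma^{-2}\sum Y_u^2W$. Set $V_u=d\Psi^\top(d\Psi\,d\Psi^\top)^{-1}Y_u$. Then $d\Psi(V_u)=Y_u$. By Lemmas~\ref{lem:smooth} and~\ref{lem:submersion}, all derivatives of the fields $V_u$ are $\Lambda^{o(1)}$. Absorb the density of $\xi_\alpha$ into $\phi$ and integrate by parts:
\[
\int\phi\,W\,d\xi_\alpha=\varsigma^{-2}\sum_u\int\bigl[\operatorname{div}(\phi V_u)\,Y_uW+\phi\,V_uY_uW\bigr]\,d\xi_\alpha .
\]
Here everything is evaluated at $(\xi_\alpha,\Psi(\xi_\alpha))$, and in the last term $V_u$ acts only on the first argument of $Y_uW$. The new functions satisfy the same eigenvalue equation as $W$, so we can repeat the step $m$ times. By Sobolev's inequality on $G$, applying $m$ fields $Y_u$ to an eigenfunction multiplies its supremum by $O(\varsigma^{m+d})$. This proves (a). For (b), apply (a) to the matrix coefficients of the irreducible representations, with $m$ fixed and large, and sum the Fourier series.
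\end{proof}

\section{Tuples that are not separated}\label{sec:counting}

In this section all geodesics are those of $g^\flat$.

\begin{proposition}\label{prop:counting}
For each $q$ there is $C_1$, independent of $A$ and $D$, such that
\[
\sum_{\text{non-separated }(\sigma_1,\dots,\sigma_q)}\ \prod_{i=1}^q\frac{e^{\gamma'\ell_i}}{J_{\sigma_i}}\leq\Lambda^{o(1)}e^{C_1D}.
\]
\end{proposition}

\begin{proof}
Choose $\iota\in(0,1)$ much smaller than the injectivity radius, and assume that $\varepsilon_0$ is much smaller than $\iota$. Choose $\beta\geq1$ such that $\varphi_t$ is $Ce^{\beta|t|}$-Lipschitz. Put
\[
b=\frac j{100\beta},\qquad\delta=2^{-j/2}.
\]
Extend the geodesics to $q$ copies of $\R$, ordered lexicographically, and let distinct copies be at infinite distance from each other. Two parameters $s,s'$ are \emph{$\delta$-twins} if $|s-s'|\geq\iota$ and $\dot c(s)$ is within $\delta$ of $\pm\dot c(s')$. On one geodesic, two parameters with $\iota\leq|s-s'|\leq2\iota$ are never twins. So if a pair of twins moves continuously and the velocities stay $\delta$-close, it remains a pair of twins, in the same order.

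Cover $[-b,\ell_i+b]$ by consecutive intervals of length $b$, starting at $-b$. We call them \emph{blocks}. Let $I^+$ be their union over all $i$. The number of blocks is $m=O(T/b)$. A block $B$ is \emph{old} if there is an isometry of $B$ into $I^+$ that sends each point to an earlier $\delta$-twin. Otherwise it is \emph{new}. It is \emph{inner} if it lies in some $[D,\ell_i-D]$.

\emph{Step 1: every inner block is repeated.} Let $B$ be inner. The tuple is not separated, so for every $s\in B$ there is $s'\in I$ with $|s-s'|\geq\iota$ and $d(c(s),c(s'))<r$. Let $s$ range over a subinterval of length $\iota/10$, and cut $I$ into $O(T)$ intervals of that length. One of these contains the points $s'$ attached to two values of $s$ at distance at least $(CT)^{-1}$. Two short geodesics that are $r$-close at two such points have velocities $CTr$-close, up to sign.

Let $B^+$ be the $b$-neighborhood of $B$. Since $CTre^{2\beta b}\leq\delta/2$, we obtain an isometry $\tau_B$, defined on $B^+$, that sends each point to a $\delta/2$-twin. Moreover $\tau_B(B)\subset I^+$.

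\emph{Step 2: the repetitions of new blocks are disjoint.} Let $B$ be inner and new. Then $\tau_B$ sends points to later points. A block that meets $\tau_B(B)$ is contained in $\tau_B(B^+)$, so $\tau_B^{-1}$ shows that it is old.

Let $B^\circ$ be $B$ shortened by $1$ at each end. Suppose that $B_1<B_2$ are inner and new, and that $\tau_{B_1}(B_1^\circ)$ meets $\tau_{B_2}(B_2^\circ)$. Then $\tau_{B_1}^{-1}\tau_{B_2}$ maps $B_2$ into $B_1^+$ and sends each point to an earlier $\delta$-twin. This is impossible, as $B_2$ is new. Hence the intervals $B^\circ$ and $\tau_B(B^\circ)$, for $B$ inner and new, are pairwise disjoint.

\emph{Step 3: the weight.} For each new block $B$, choose $v_B\in\cS_b$ whose orbit stays within $\varepsilon_0$ of $\dot c|_B$. If $B$ is inner, the integrals of $\psi$ over $B^\circ$ and over $\tau_B(B^\circ)$ both equal $\psi_b(v_B)+O(1)$. This also holds when $\tau_B$ reverses orientation, by the symmetry of $J$. The rest of $I^+$ consists of $O(m)$ intervals. On each of them $\int(\gamma'-\psi)\leq C$, by a single term of \eqref{eq:pressure}. Thus
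\begin{equation}\label{eq:weight}
\prod_i\frac{e^{\gamma'\ell_i}}{J_{\sigma_i}}\leq C^{m+b}\prod_{B\text{ inner and new}}e^{2\gamma'b-2\psi_b(v_B)} .
\end{equation}

\emph{Step 4: coding.} We record the following data:
\begin{itemize}
\item the number of blocks of each geodesic, and each $\ell_i$ up to an error $\varepsilon_0$;
\item which blocks are new, and which are inner;
\item for each old block, its isometry into $I^+$, up to an error $T^{-2}$;
\item for each new block, the vector $v_B$.
\end{itemize}
These data determine the tuple. Indeed, they give $c$ on new blocks up to an error $\varepsilon_0$. A point of an old block can be replaced by the recorded approximation of its earlier twin. This creates an error $O(\delta+T^{-2})$, and moves the parameter back by at least $\iota/2$ or to an earlier geodesic. After $O(T)$ replacements we reach a new block. So $c$ is known everywhere up to an error $2\varepsilon_0$, which determines the homotopy classes.

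The first three items take at most $(CT)^{Cm}$ values. There are $O(D/b)$ blocks that are not inner, and $|\cS_b|\leq Ce^{Cb}$, so their vectors take at most $e^{C_1D}$ values. By \eqref{eq:pressure}, summing \eqref{eq:weight} over the vectors of the inner new blocks gives at most $C^{m+b}$. Finally
\[
m\log T+b=O\bigl((\log\Lambda)^{2/3}\log\log\Lambda\bigr)=o(\log\Lambda).\qedhere
\]
\end{proof}

\section{Resolvent estimates}\label{sec:resolvent}

Let $\tau\geq2$ be an integer, and fix a probability density $\rho\in C_c^\infty(\tau,\tau+1)$. Throughout this section, $\eta\in\Z$ and the type $\lambda$ satisfy
\[
\Lambda\leq(\eta^2+\lambda^2)^{1/2}\leq2\Lambda .
\]
On functions of type $\lambda$ we consider
\[
L=\int\rho(t)e^{-i\eta t}e^{-tX}\,dt,\qquad\Pi=\vartheta(\Lambda^{-3}\sqrt\Delta),
\]
where $\vartheta\in C_c^\infty((-2,2),[0,1])$ equals $1$ on $[-1,1]$.

\subsection{Square-root cancellation up to logarithmic times}

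\begin{proposition}\label{prop:log}
There is $N_1$, depending only on the box, with the following property. Almost surely, for all integers $\tau\geq2$ and $A_0\geq1$, for $\Lambda$ large enough and all $\eta,\lambda$ as above,
\[
\|\Pi L^m\Pi\|_{L^2\to L^2}\leq\Lambda^{N_1}e^{-\gamma'\tau m},\qquad1\leq m\leq A_0\log\Lambda .
\]
\end{proposition}

\begin{proof}
Fix $\tau$ and $A_0$, and take $A=(\tau+2)A_0$ and $D=(6/a)\log\Lambda$. Choose an orthonormal basis of joint eigenfunctions of $\Delta$ and $\Delta_G$. For some $N_0$, at most $\Lambda^{N_0}$ of them are not killed by $\Pi$, and these satisfy $\|e\|_{C^p}\leq C_p\Lambda^{N_0+3p}$. Let $e,e'$ be two of them, of type $\lambda$.

The operator $L^m$ is given by the density $\rho_m=\rho^{*m}$. It is supported in $[\tau m,(\tau+1)m]$, and its derivatives are bounded by those of $\rho$. The volumes of $g$ and of the reference metric differ by a bounded function of the base point. So \eqref{eq:polar} gives $|\langle L^me,e'\rangle|^2\leq C\iint|S(x,y)|^2$, with the reference volume on $M\times M$, where
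\[
S(x,y)=\sum_{\sigma:x\to y}\frac{\rho_m(\ell_\sigma)}{J_\sigma}\,e^{-i\eta\ell_\sigma}\int_Ge(\fs_i(v_-)k)\,\overline{e'}(\fs_{i'}(v_+)k_\sigma k)\,dk .
\]
Fix $x,y$ and expand $|S|^2$ as a sum over pairs. By \eqref{eq:flat} and Proposition~\ref{prop:counting}, the non-separated pairs contribute at most
\[
\Lambda^{4N_0+6C_1/a+o(1)}e^{-2\gamma'\tau m}.
\]

For a separated pair, we average first over $\xi_\alpha$. The factor belonging to $\sigma_2$ is constant. In the factor belonging to $\sigma_1$, the integral over $G$ has the form $f(\xi_\alpha,k_{\sigma_1})$ with $\Delta_Gf=\lambda^2f$. The function $f$ depends on its first argument only through $v_\pm$, whose derivatives are $O(e^{-aD/2})=O(\Lambda^{-3})$. Hence all the $\xi_\alpha$-derivatives of $f$ are $O(\Lambda^{2N_0})$. Those of $\phi=\rho_m(\ell_{\sigma_1})/J_{\sigma_1}$ are at most $\Lambda^{o(1)}$. Lemma~\ref{lem:oscillation}\,(a) shows that the pair contributes $O(\Lambda^{-\infty})$. There are at most $e^{CT}=\Lambda^{CA}$ pairs, so all separated pairs together contribute $O(\Lambda^{-\infty})$.

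Thus $\E|\langle L^me,e'\rangle|^2\leq\Lambda^Ne^{-2\gamma'\tau m}$ for large $\Lambda$, with $N$ independent of $\tau$ and $A_0$. Now sum over $e,e'$ to bound the Hilbert--Schmidt norm. There are at most $\Lambda^{N_0+3}$ triples $(\eta,\lambda,m)$. Markov's inequality and the Borel--Cantelli lemma conclude the proof.
\end{proof}

\subsection{An anisotropic norm}
The rest of this section concerns a fixed metric in the box. Dually to \eqref{eq:splitting}, write covectors as $\zeta=\zeta_++\zeta_-+\zeta_c$. Under the lifted flow, the first component expands at rate at least $a$, the second contracts at rate at least $a$, and the third keeps its size up to a constant factor. We have $\zeta_c=0$ exactly when $\zeta$ vanishes on $\R X\oplus\mathbb V$. So $\mathcal C=\Delta_G-X^2$ is elliptic on $\{\zeta_c\neq0\}$.

Let $\Gamma(u)=\{|\zeta_+|<u(|\zeta_-|+|\zeta_c|)\}$. Choose pseudodifferential operators $P_0,P$ of order zero such that:
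\begin{itemize}
\item $P_0$ is microlocally the identity near $\overline{\Gamma(1/2)}$, and $\WF(P_0)\subset\Gamma(1)$;
\item $P$ is microlocally the identity near $\overline{\Gamma(2)}$, and $\WF(P)\subset\Gamma(3)$.
\end{itemize}
The cones are only continuous, which is enough for this choice. Fix an integer $s$ with $as>\gamma'$, and set
\[
\|u\|_\cH=\|Pu\|_{H^s}+\|u\|_{H^{-s}} .
\]

\begin{lemma}\label{lem:high}
If $\tau$ is large enough, then for $\Lambda$ large enough and all smooth $u$ of type $\lambda$,
\[
\|L(1-\Pi)u\|_\cH\leq e^{-\gamma'\tau}\|u\|_\cH .
\]
\end{lemma}

\begin{proof}
Write $P=P_1+P_2$, with $\WF(P_1)\subset\{\zeta_c\neq0\}$ and $\WF(P_2)\subset\Gamma(3)\cap\{|\zeta_c|<|\zeta_-|\}$. Let $t\in[\tau,\tau+1]$. Constants $C$ do not depend on $\tau$, while constants $C_\tau$ may.

For $\tau$ large, the lifted flow at time $-t$ maps $\Gamma(3)$ into $\Gamma(1/2)$, so $P_2e^{-tX}(1-P_0)$ is smoothing. At time $-t$ it also expands the covectors of $\WF(P_2)$ by a factor at least $e^{at}/C$. At time $t$ it expands those of $\WF(1-P_0)$ by such a factor. An operator of order zero is bounded by twice the supremum of its principal symbol, up to a term of lower order. A change of variables therefore gives
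\begin{align*}
\|P_2e^{-tX}f\|_{H^s}&\leq Ce^{-as\tau}\|P_0f\|_{H^s}+C_\tau\bigl(\|P_0f\|_{H^{s-1}}+\|f\|_{H^{-s-1}}\bigr),\\
\|e^{-tX}f\|_{H^{-s}}&\leq Ce^{-as\tau}\|f\|_{H^{-s}}+C_\tau\bigl(\|P_0f\|_{H^{s-1}}+\|f\|_{H^{-s-1}}\bigr).
\end{align*}
For the second line we wrote $f=(1-P_0)f+P_0f$. The same bounds hold with $L$ in place of $e^{-tX}$.

Integrating by parts in $t$, each factor $X$ applied to $L$ costs $O(\Lambda)$. For $f$ of type $\lambda$, ellipticity thus gives
\[
\|P_1Lf\|_{H^s}\leq C\bigl(\|\mathcal C^{2s}Lf\|_{H^{-3s}}+\|Lf\|_{H^{-3s}}\bigr)\leq C_\tau\Lambda^{4s}\|f\|_{H^{-3s}} .
\]

Now take $f=(1-\Pi)u$. For $p\geq0$, the operators $\Lambda^{3p}(1-\Pi)$ form a bounded family of order $p$. Since $\WF(P_0)$ and $\WF(1-P)$ are disjoint, we get
\[
\|P_0f\|_{H^{s-p}}+\|f\|_{H^{-s-p}}\leq C_p\Lambda^{-3p}\|u\|_\cH .
\]
Using this for $p=0,1,2s$ yields $\|Lf\|_\cH\leq(Ce^{-as\tau}+C_\tau\Lambda^{-2})\|u\|_\cH$. Choose $\tau$, and then $\Lambda$, large.
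\end{proof}

\subsection{Proof of Theorem~\ref{thm:modes}}
Take a metric for which Proposition~\ref{prop:log} holds. Fix $\tau$ as in Lemma~\ref{lem:high}, and so large that $e^{\varepsilon\tau}\geq4e^{\gamma'}$. Put $\theta=e^{-\gamma'\tau}$, $K=L\Pi$ and $K'=L(1-\Pi)$.

The operator $\Pi$ maps $H^{-s}$ to $H^s$ with norm $O(\Lambda^{6s})$. Hence there is $N_2$, independent of $A_0$, such that for large $\Lambda$
\[
\|K'\|_\cH\leq\theta,\qquad\|K\|_\cH\leq\Lambda^{N_2}\theta,\qquad\|KL^pK\|_\cH=\|L\,\Pi L^{p+1}\Pi\|_\cH\leq\Lambda^{N_2}\theta^{p+2}
\]
whenever $p+1\leq A_0\log\Lambda$. Expand $L^m=(K+K')^m$ according to the first and last occurrence of $K$:
\[
L^m=K'^m+\sum_{u+v=m-1}K'^uKK'^v+\sum_{u+p+v=m-2}K'^uKL^pKK'^v .
\]
We obtain $\|L^m\|_\cH\leq3m^2\Lambda^{N_2}\theta^m$ for $1\leq m\leq A_0\log\Lambda$. Choose $A_0>(N_2+1)/(\varepsilon\tau)$. For $m_0=\lfloor A_0\log\Lambda\rfloor$ and $\Lambda$ large, this gives $\|L^{m_0}\|_\cH\leq(e^{\varepsilon\tau}\theta)^{m_0}$. Dividing $m$ by $m_0$ with remainder,
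\begin{equation}\label{eq:powers}
\|L^m\|_\cH\leq\Lambda^{N_2+1}e^{-(\gamma'-\varepsilon)\tau m}\qquad\text{for all }m\geq0 .
\end{equation}

Let $\Re z\geq-\gamma'+2\varepsilon$ and $|\Im z-\eta|\leq1$. Define
\[
\widehat\rho(z)=\int\rho(t)e^{(z-i\eta)t}\,dt,\qquad
\mathcal B(z)=\int\rho(t)e^{(z-i\eta)t}\int_0^te^{-zu}e^{-uX}\,du\,dt ,
\]
so that $(X+z)\mathcal B(z)=\widehat\rho(z)-L$. The argument of the first integrand varies by at most $1$ on the support of $\rho$. Hence
\[
|\widehat\rho(z)|\geq\tfrac12e^{-\gamma'}e^{-(\gamma'-2\varepsilon)\tau}\geq2e^{-(\gamma'-\varepsilon)\tau}.
\]
By \eqref{eq:powers}, the series $\mathcal B(z)\sum_{m\geq0}\widehat\rho(z)^{-m-1}L^m$ converges on this half-strip as a map $H^s\to H^{-s}$. It is a holomorphic right inverse of $X+z$. For $\Re z$ large, $X+z$ is invertible on $H^{-s}$, so the series equals $\RR_\lambda(z)$. Its norm is $O(\Lambda^{N_2+1})$ for $\Re z\leq1$. As $\eta$ varies, these half-strips cover the region in the theorem. \qed

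\section{Optimality of the half-plane}\label{sec:optimal}

\subsection{A lower bound in mean square}
Fix an integer $A_0$ and an $\varepsilon$-box with $\varepsilon\leq(200A_0)^{-1}$. Put $t=A_0\log\Lambda$, $A=2A_0$ and $D=j$. Choose $\vartheta_1\in C_c^\infty((\frac12,\frac32),[0,1])$ equal to $1$ on $[\frac34,\frac54]$, and set
\[
\rho_0(u)=\exp\Bigl(\gamma_1u-\frac{(u-t)^2}{2t}\Bigr),\qquad\rho(u)=\vartheta_1(u/t)\rho_0(u).
\]
For two indices $i,i'$ and an irreducible unitary representation $\pi$ of $G$, of dimension $d_\pi$ and type $\lambda_\pi$, let
\[
\fa_\sigma=\frac{\rho(\ell_\sigma)}{J_\sigma}\kappa_i(v_-)\kappa_{i'}(v_+)\geq0,\qquad S_\pi^{ii'}(x,y)=\sum_{\sigma:x\to y}\fa_\sigma\,\pi(k_\sigma).
\]
If $\fa_\sigma\neq0$ for one value of the coordinates of level $j$, then $k_\sigma$ is defined for all their values, provided $\Lambda$ is large. Finally put
\[
Q=\sum_{i,i'}\ \sum_{\lambda_\pi\geq\Lambda^{1/2}}d_\pi e^{-\lambda_\pi^2/\Lambda^2}\iint\|S_\pi^{ii'}(x,y)\|_{\mathrm{HS}}^2\,dx\,dy .
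\]

\begin{lemma}\label{lem:lower}
Almost surely, $Q\geq1$ for all large $\Lambda$.
\end{lemma}

\begin{proof}
Expanding the square,
\[
Q=\sum_{i,i'}\iint\sum_{\sigma_1,\sigma_2}\fa_{\sigma_1}\fa_{\sigma_2}\,\fh(k_{\sigma_1}k_{\sigma_2}^{-1}),\qquad
\fh=\sum_{\lambda_\pi\geq\Lambda^{1/2}}d_\pi e^{-\lambda_\pi^2/\Lambda^2}\tr\pi .
\]
We have $\fh=\fh_1-\fh_2$, where $\fh_1\geq0$ is the heat kernel of $G$ at time $\Lambda^{-2}$, and $\fh_2$ is the sum of its modes with $\lambda_\pi<\Lambda^{1/2}$. Weyl's law on $G$ gives
\[
\fh_1(1)\asymp\Lambda^d,\qquad|\fh_2|\leq C\Lambda^{d/2},\qquad|\fh|\leq C\Lambda^d,\qquad\|\fh\|_{L^1}\leq1+\|\fh_2\|_{L^2}\leq C\Lambda^{d/4}.
\]
Since $e^{\varepsilon T}\leq\Lambda^{1/100}$, Proposition~\ref{prop:counting} and \eqref{eq:flat} give
\begin{equation}\label{eq:amplitudes}
\sum_{\text{non-separated }(\sigma_1,\dots,\sigma_q)}\ \sup\ \fa_{\sigma_1}\cdots\fa_{\sigma_q}\leq\Lambda^{q/100+o(1)},
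\end{equation}
where the supremum is over the coordinates of level $j$. Write $Q=Q_0+Q_1$, where $Q_0$ collects the non-separated pairs and $Q_1$ the separated ones.

The diagonal pairs are not separated. By polar coordinates and \eqref{eq:Z}, for each metric in the box and large $\Lambda$,
\[
\sum_{i,i'}\iint\sum_\sigma\fa_\sigma^2\asymp\int\rho(u)^2Z_u\,du\geq C^{-1}e^{-3\varepsilon t}\geq\Lambda^{-1/50}.
\]
Using $\fh_1\geq0$ off the diagonal, and \eqref{eq:amplitudes} for the terms with $\fh_2$, we get
\[
Q_0\geq C^{-1}\Lambda^{d-1/50}-\Lambda^{d/2+1/50+o(1)}\geq2\Lambda^{d-1/25}.
\]

To estimate $\E|Q_1|^2$, we may fix $i,i',x,y$ by the Cauchy--Schwarz inequality. We then have a sum over quadruples in which the pairs $(\sigma_1,\sigma_2)$ and $(\sigma_3,\sigma_4)$ are separated.

Suppose that the quadruple is separated. Only one of its geodesics depends on $\xi_\alpha$. Expand the factor $\fh$ that contains this geodesic, and apply Lemma~\ref{lem:oscillation}\,(a) to each term, with $\eta=0$ and $\varsigma=\lambda_\pi\geq\Lambda^{1/2}$. All such quadruples together contribute $O(\Lambda^{-\infty})$.

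Suppose that the quadruple is not separated. Bound the amplitudes by their supremum and $|\fh(k_{\sigma_3}k_{\sigma_4}^{-1})|$ by $C\Lambda^d$. Lemma~\ref{lem:oscillation}\,(b), applied to the pair $(\sigma_1,\sigma_2)$, bounds the average of $|\fh(k_{\sigma_1}k_{\sigma_2}^{-1})|$ by $\Lambda^{d/4+o(1)}$.

With \eqref{eq:amplitudes} we conclude that $\E|Q_1|^2\leq\Lambda^{5d/4+1/25+o(1)}$. So $|Q_1|\geq\Lambda^{d-1/25}$ has probability at most $\Lambda^{-3d/4+3/25+o(1)}$. This is summable over dyadic $\Lambda$, since $d\geq1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}\,(ii)}
Take a metric satisfying (i), and satisfying Lemma~\ref{lem:lower} for every $A_0$, every $\varepsilon\leq(200A_0)^{-1}$ in our sequence, and every box of our countable covers that contains it. Almost every metric has these properties. Write $\gamma=\gamma(g)$. Suppose that $\RR$ continues meromorphically to a neighborhood of the square
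\[
\{|\Re z+\gamma|\leq\delta,\ |\Im z|\leq\delta\},\qquad0<\delta\leq\tfrac14 .
\]
Below, $N$ denotes exponents that depend on $g$ and $\delta$, but not on $A_0$ or on the box. We take $\varepsilon\leq\delta^2/16$.

\emph{Decay of high types.} The polar parts of $\RR$ commute with $G$ and have finite rank, so they vanish on all but finitely many types. For $\lambda$ large, $\RR_\lambda$ is therefore holomorphic on the square and on $\{\Re z\geq-\gamma+\delta^2/8\}$. By (i) and the Banach--Steinhaus theorem, it is $O((1+|z|)^N)$ as a map $H^N\to H^{-N}$ on the part of this set where $\Re z\leq1$, uniformly in $\lambda$. For $f_1,f_2$ of type $\lambda$, Laplace inversion gives
\[
\int_0^\infty\rho_0(u)\langle e^{-uX}f_1,f_2\rangle\,du=\frac{\sqrt{2\pi t}}{2\pi i}\int_{\Re z=1}e^{t(w+w^2/2)}\langle\RR_\lambda(z)f_1,f_2\rangle\,dz,\qquad w=z+\gamma_1 .
\]
Move the contour to the line $\Re z=-\gamma+\delta^2/8$ for $|\Im z|\geq\delta$, joined by the top, left and bottom sides of the square. On the left side, $\Re(w+w^2/2)\leq-\delta/4$. On the rest of the contour, $\Re(w+w^2/2)\leq-(\Im z)^2/4\leq-\delta^2/4$.

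The contour shift used for \eqref{eq:expansion} also shows that the correlations of type $\lambda$ are $O(e^{-(\gamma-\delta^2/8)u})$. Replacing $\rho_0$ by $\rho$ only affects the range $|u-t|\geq t/4$, and so costs $O(e^{-t/100})$. With $c=\delta^2/10$ we obtain
\begin{equation}\label{eq:toofast}
\Bigl|\int\rho(u)\langle e^{-uX}f_1,f_2\rangle\,du\Bigr|\leq Ce^{-ct}\|f_1\|_{H^N}\|f_2\|_{H^N}.
\end{equation}

\emph{Deriving the contradiction.} Let $\phi_1,\phi_2\in C^\infty(M)$ and $\lambda=\lambda_\pi\geq\Lambda^{1/2}$. Define matrix-valued functions of type $\lambda$ by
\[
F_1(\fs_i(v)k)=\phi_1\kappa_i(v)\,\pi(k)^{-1},\qquad F_2(\fs_{i'}(v)k)=\phi_2\kappa_{i'}(v)\,\pi(k).
\]
By \eqref{eq:polar},
\[
\int\rho(u)\int(F_2\circ\Phi_u)F_1\,d\mu\,du=\iint S_\pi^{ii'}(x,y)\phi_1(x)\phi_2(y)\,dx\,dy .
\]
So \eqref{eq:toofast} gives $\|S_\pi^{ii'}\|_{H^{-N}(M\times M)}\leq C\lambda^Ne^{-ct}$, after increasing $N$.

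On the other hand, $S_\pi^{ii'}$ has at most $e^{Ct}$ terms. Lemma~\ref{lem:smooth} gives $\|S_\pi^{ii'}\|_{H^m}\leq C_m\lambda^{m+d}e^{C't}$ for every $m$, with $C'$ independent of $m$. We interpolate between these two bounds, with weight $N/(m+N)$ on the second. For $m$ large this yields
\[
\|S_\pi^{ii'}\|_{L^2}\leq C\lambda^{2N+d}e^{-ct/2}.
\]
Summing over $\pi$, we find $Q\leq C\Lambda^{4N+3d}e^{-ct}=C\Lambda^{4N+3d-cA_0}$. Choose $A_0>(4N+3d)/c$, and then $\varepsilon$ and a box containing the metric. For large $\Lambda$ this contradicts Lemma~\ref{lem:lower}. \qed

\end{document}
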